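\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,tikz-cd}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Vin}{\mathrm{Vin}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\KS}{\mathrm{KS}}
\newcommand{\hot}{\mathbin{\hat\otimes}}
\DeclareMathOperator{\Spa}{Spa}
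\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{construction}[thm]{Construction}

\begin{document}
\title{Grothendieck-Messing theory at positive radius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the analytic vectors of a fixed radius on a $p$-adic Lie tower are the functions on a finite-dimensional rigid analytic object, which we call a tube. The tube is a rigid variety when the geometric Sen morphism is everywhere injective, and an Artin stack in general. It lifts canonically to $B_{\dR}^+$, and for towers over a $p$-adic field it is open in a period space given by the Riemann-Hilbert correspondence. For Shimura varieties, this refines Jiang's Grothendieck-Messing theory from germs to tubes and extends its analytic form across the toroidal boundary. It also identifies the analytic vectors of completed cohomology with the coherent cohomology of an open subset of an algebraic variety. Finally, we determine the de Rham towers for which the homogeneous period domain is a local model.
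\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this article is to show that the Grothendieck-Messing theory of locally analytic Shimura varieties, found by Jiang in \cite{J1}, is the limit of a statement about ordinary rigid varieties, and to extend that statement to arbitrary $p$-adic Lie towers.

Fix a prime $p$, a Shimura datum with group $G$ and Hodge cocharacter $\mu$, and a tame level $K^p$. By the work of Pan (\cite{Pan}) and Rodr\'iguez Camargo (\cite{RC2}), the locally analytic vectors of completed cohomology are computed by the sheaf of locally analytic functions at infinite level. Jiang makes this sheaf the structure sheaf of an analytic stack $\mX^{\la}_{K^p}$. Following the local case (\cite{DRC}), this stack has a period map to a quotient of the homogeneous space
\[
\Per=M^c_\mu\backslash\bigl((N_\mu\backslash G^c)\times(N_\mu^{\std}\backslash G^c)\bigr).
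\]
The main theorem (\cite[Theorem 1.3.3]{J1}) asserts that the square
\begin{equation}\label{eqJiang}
\begin{tikzcd}
\mX^{\la}_{K^p}\arrow[r]\arrow[d]&\Per/G^c\arrow[d]\\
\varprojlim_{K_p}\mX^{\dR}_{K^pK_p}\arrow[r]&\Per^{\dR}/G^c
\end{tikzcd}
\end{equation}
is Cartesian, where $(-)^{\dR}$ is the analytic de Rham stack. Over the toroidal boundary it gives a variant with algebraic logarithmic de Rham stacks.

Two later works go further. In \cite{J2}, Jiang shows that subvarieties of Vinberg semigroups are local models for the $B_{\dR}^+$-thickenings of $\mX^{\la}_{K^p}$. In \cite{ALRS}, Ansch\"utz, Le Bras, Rodr\'iguez Camargo and Scholze describe locally analytic vectors of towers over smooth rigid spaces through the analytic Hodge-Tate stack.

These results concern germs: the radius of analyticity tends to zero and the level tends to infinity. We keep both of them fixed.

\subsection{Tubes}

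Let $X$ be a smooth rigid variety over $C=\mathbb{C}_p$ with a strict normal crossings divisor $D$. Let $\tilde X\to X$ be a pro-Kummer \'etale torsor under a compact $p$-adic Lie group $K\subset\GL_\nu(\QQ_p)$ with Lie algebra $\fg$. For rational $r>1/(p-1)$, let $\GG_r$ be the exponential of the closed ball of radius $p^{-r}$ in $\fg$, and let $\GG_r^\circ$ be the exponential of the open ball. We write $B_n=B_{\dR}^+/t^n$ and $\BB_n=\BB_{\dR}^+/t^n$, so that $\BB_1=\hat\mO$. The tower is called \emph{nondegenerate} if its geometric Sen morphism $T_X(-\log D)\otimes\hat\mO(1)\to\fg\otimes\hat\mO$ is injective on every fibre.

\begin{thm}[Theorems \ref{thmTube} \& \ref{thmStack}]\label{thmIntroA}
Let $K'\subset K$ be an open subgroup contained in $\GG_r$, and let $X_{K'}=\tilde X/K'$.

(1) Assume that the tower is nondegenerate. Locally on $X_{K'}$, the $\GG_r$-analytic vectors of $\hat\mO_{\tilde X}$ form an affinoid algebra. These algebras glue to a rigid variety $W_{r,K'}$ of dimension $\dim\fg$, smooth over $X_{K'}$. The $\GG_r$-analytic vectors of $\BB_n$ define a flat lift $W_{r,K',n}$ to $B_n$. Shrinking the radius gives open immersions, and the locally analytic tower is $\tilde X^{\la}_n=\varprojlim_{r,K'}W_{r,K',n}$.

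(2) For an arbitrary tower and $K'\subset\GG_r^\circ$, the tube $W^\circ_{r,K',n}$ of the open group $\GG_r^\circ$ exists as an Artin stack. Its coherent cohomology $R\Gamma(W^\circ_{r,K',n},\mO)$ is the complex of derived $\GG_r^\circ$-analytic vectors of $R\Gamma(\tilde X,\BB_n)$.

(3) This stack is a space if and only if the tower is nondegenerate, if and only if the higher locally analytic vectors of $\hat\mO_{\tilde X}$ vanish locally.
\end{thm}

No lift of $X$ is chosen here. The tube lifts by itself, much as the universal vector extension of an abelian variety does in \cite{Mes}.

\begin{rmk}
The closest precedent for (1) is the theorem of Berger and Colmez on $p$-adic Lie extensions of a local field (\cite[\S6]{BC16}). For modular curves, Pan describes the locally analytic functions by power series (\cite[\S4.3]{Pan}). The role of nondegeneracy for \emph{locally} analytic vectors is known: see \cite{Pan}, \cite{RC1}, \cite{ALRS} and \cite{QY}. For de Rham period rings of local fields, see \cite{GPP}.
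\end{rmk}

\subsection{Period maps}

Suppose now that the tower is \emph{arithmetic}. This means that it is defined over a finite extension of $\QQ_p$, that its geometric monodromy along $D$ is unipotent, and that $K$ is open in $G(\QQ_p)$ for a linear algebraic group $G$. It need not be de Rham. The Riemann-Hilbert correspondence of \cite{LZ} and \cite{DLLZ2} gives a $G$-torsor with a $t$-connection. We define the \emph{period space} $\sH_{K',n}$ to be its space of leaves modulo $t^n$. For $n=1$, this is the quotient of the Higgs torsor by the exponential of its Higgs field.

\begin{thm}[Theorem \ref{thmPeriod}]
For every arithmetic tower there is a canonical open immersion $W^\circ_{r,K',n}\hookrightarrow\sH_{K',n}$.
\end{thm}

Suppose further that $G$ is reductive and that the tower is de Rham, with Hodge cocharacter $\mu$. Let $\Vin\to\mathbb{A}^1$ be the Vinberg degeneration of $G$ to $\Per$, and let $\Vin_n$ be its fibre over $t\in B_n$. In \S\ref{subsecLogDR} we define analytic logarithmic de Rham stacks $(-)^{\dR}_{\log}$.

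\begin{thm}[Theorem \ref{thmGM}]\label{thmIntroC}
For a nondegenerate de Rham tower there are canonical commutative squares
\[
\begin{tikzcd}[column sep=small]
W_{r,K',n}\arrow[r]\arrow[d]&{[G\backslash\Vin_n]}\arrow[d]\\
(W_{r,K',n})^{\dR}_{\log}\arrow[r]&{[G\backslash\Vin_n^{\dR}]}
\end{tikzcd}
\qquad
\begin{tikzcd}[column sep=small]
\tilde X^{\la}_n\arrow[r]\arrow[d]&{[G\backslash\Vin_n]}\arrow[d]\\
\varprojlim_{K'}X^{\dR}_{K',\log}\arrow[r]&{[G\backslash\Vin_n^{\dR}]}.
\end{tikzcd}
\]
Each of them is Cartesian if and only if the Kodaira-Spencer map $T_X(-\log D)\to\fg_{\dR}/\Fil^0$ is an isomorphism.
\end{thm}

The condition holds on the toroidal compactifications of every Shimura variety. The square (\ref{eqJiang}) is the square on the right, for $n=1$ and away from the boundary. We also obtain the following description of completed cohomology.

\begin{cor}[Corollary \ref{corShimura}]
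For any Shimura variety, the derived $\GG_r^\circ$-analytic vectors of completed cohomology with coefficients in $C$ are the cohomology of the structure sheaf of an analytic open subset of the algebraic variety $\mathcal{M}_{\dR}\times^{M^c_\mu}(N_\mu\backslash G^c)$, which lies over a toroidal compactification of finite level.
\end{cor}

\begin{rmk}
The appearance of $\Vin$ for locally analytic Shimura varieties is due to \cite{J2}. What Theorem \ref{thmIntroC} adds is the square at positive radius and finite level, the analytic form at the boundary, and the criterion for general de Rham towers. We neither use nor prove that $\tilde X$ is perfectoid. Our radii are confined to the domain of the exponential, and we do not treat the rest of the Fargues-Fontaine curve.
\end{rmk}

\subsection{Organization of the paper}
Section \ref{secTubes} constructs the tubes and uses only classical rigid geometry and perfectoid spaces. Section \ref{secGM} constructs the period maps and deduces the Cartesian squares. Analytic stacks enter in \S\ref{subsecLogDR}.

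\subsection{Notation}
We fix a compatible system of roots of unity. It determines $t\in B_{\dR}^+$ and trivializes all Tate twists. Algebraic groups are identified with their analytifications. For $d$-tuples $v$ and $\Theta$ we write $v\Theta=\sum_iv_i\Theta_i$; when $v\in\hat\ZZ^d$, this refers to the $p$-adic components of $v$. The Koszul complex of commuting operators $\delta_1,\dots,\delta_d$ on $M$ is denoted by $\Kos(\delta;M)$.

\section{Tubes of \texorpdfstring{$p$}{p}-adic Lie towers}\label{secTubes}

In this section we prove Theorem \ref{thmIntroA}.

Subsection \ref{subsecSetUp} fixes the notation and recalls the properties of toric towers. In Subsection \ref{subsecDecomp} we decomplete the torsor and compute its analytic vectors over a finite cover. In Subsection \ref{subsecTube} we descend this computation and lift it to $B_n$. Subsection \ref{subsecDeg} removes the nondegeneracy hypothesis.

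\subsection{Set-up}\label{subsecSetUp}

\begin{notation}
Let $X$ be a quasi-compact separated smooth rigid variety over $C$ of pure dimension $d$. It carries the log structure of a strict normal crossings divisor $D$, which may be empty. A \emph{tower} is a pro-Kummer \'etale right torsor $\tilde X\to X$ under a compact $p$-adic Lie group $K$, together with a continuous representation $\rho:K\to\GL_\nu(\QQ_p)$. We put $\fg=\Lie\rho(K)$ and $\ell=\dim\fg$, and $X_H=\tilde X/H$ for open $H\subset K$.

By Ado's theorem, every $K$ has a representation $\rho$ with finite kernel. We allow larger kernels to accommodate the conventions of \cite[\S3.3]{J1}.
\end{notation}

Matrices carry the supremum norm. For rational $r>1/(p-1)$, let $\fg_r$ be the closed ball of radius $p^{-r}$ in $\fg$, viewed as a rigid space over $\QQ_p$. The coefficients of degree $k$ of the Baker-Campbell-Hausdorff (BCH) series have absolute value at most $p^{(k-1)/(p-1)}$. Hence $\GG_r=\exp(\fg_r)$ is an affinoid group. For $r\ge1/(p-1)$ we put $\GG_r^\circ=\bigcup_{r'>r}\GG_{r'}$. A pair $(r,K')$ is \emph{admissible} if $K'\subset K$ is an open subgroup and $\rho(K')\subset\GG_r$.

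\begin{dfn}
Let $(r,K')$ be admissible. Let $K'$ act on the sheaf $\BB_n\hot_{\QQ_p}\mO(\GG_r)$ over $\tilde X$ by $(kF)(x,g)=F(xk,\rho(k)^{-1}g)$. We denote by $\mF_{r,n}$ its descent to the pro-Kummer \'etale site of $X_{K'}$, and we put
\[
\mA_{r,n}(V)=H^0(V,\mF_{r,n}).
\]
Evaluation at $g=1$ identifies this ring with the $\GG_r$-analytic vectors of $\BB_n(\tilde V)$, where $\tilde V=V\times_{X_{K'}}\tilde X$. As in \cite{RJRC}, the derived $\GG_r^\circ$-analytic vectors and the derived locally analytic vectors over $V$ are, respectively,
\[
R\varprojlim_{r'>r}R\Gamma(V,\mF_{r',n})\qquad\text{and}\qquad\varinjlim_{r,H}R\Gamma(\tilde V/H,\mF_{r,n}).
\]
\end{dfn}

\begin{construction}
A \emph{chart} is an open affinoid $U\subset X$ with a map $(T_1,\dots,T_d)$ to the unit polydisc, such that the map is a composite of rational localizations and finite \'etale maps, and $D\cap U=\{T_1\cdots T_d=0\}$. An open $V\subset X_{K'}$ is \emph{small} if it is a rational subset of $U\times_XX_{K'}$ for some chart $U$.

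For open normal $H\subset K'$ and $m\ge1$, let $V_{H,m}=\Spa A_{H,m}$ be the finite Kummer \'etale cover of $V_H=\tilde V/H$ that extracts $m$-th roots of the $T_i$. The limit of these covers is a log affinoid perfectoid $\Spa R$. It is Galois over $V$ with group $K'\times\Gamma$, where $\Gamma=\hat\ZZ^d$. We give $R$ the spectral norm. The following facts are standard consequences of Abhyankar's lemma and almost purity (\cite[\S\S4--6]{Sch}, \cite[\S\S4.2, 5.4, 6.1]{DLLZ1}).

(T1) $R\Gamma(V_{H,m},\mF_{r,n})=R\Gamma(H\times m\Gamma,\BB_n(R)\hot\mO(\GG_r))$, and the sequence $0\to\BB_{n-1}(R)\xrightarrow{t}\BB_n(R)\to R\to0$ is exact.

(T2) For $i>0$, the groups $H^i(H,R^\circ)$ and $H^i(H,R^\circ/p^a)$ are almost zero.

(T3) For each $H$ and sufficiently divisible $m_0$, the Banach space $R^H$ is the completed direct sum of the $A_{H,m_0}T^a$ for $a\in(\QQ\cap[0,1/m_0))^d$. If $m_0\mid m$, then $A_{H,m}$ is the sum of the terms with $ma\in\ZZ^d$.
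\end{construction}

Let $\tau_1,\dots,\tau_d$ be the standard generators of $m\Gamma$. In (T3), let $Q_i$ be the completed sum of the terms for which $i$ is the least index with $ma_i\notin\ZZ$. Then
\begin{equation}\label{eqQ}
R^H=A_{H,m}\oplus Q,\qquad Q=Q_1\oplus\dots\oplus Q_d.
\end{equation}
On each term of $Q_i$, the element $\tau_i$ acts by a root of unity $\zeta\neq1$, and $|\zeta-1|\ge p^{-1}$. Therefore the projections in (\ref{eqQ}) and the operators $(\tau_i-1)^{-1}$ on $Q_i$ are bounded independently of $m$.

\begin{lem}\label{lemTate}
Let $M$ be a Banach $A_{H,m_0}$-module with commuting bounded linear operators $\delta_1,\dots,\delta_d$. For sufficiently divisible $m$, let $\gamma\in m\Gamma$ act on $R^H\hot_{A_{H,m_0}}M$ by $\gamma\otimes\exp(\gamma\delta)$. Then
\[
R\Gamma(m\Gamma,R^H\hot M)\cong\Kos(\delta;A_{H,m}\otimes M),
\]
functorially in $M$. In degree $0$ the isomorphism is given by the inclusion.
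\end{lem}
\begin{proof}
Take $m$ with $\|m\delta_i\|\le p^{-2}$ for all $i$. The left side is the Koszul complex of the $\tau_i-1$. On a term $T^aM$ of $Q_i\hot M$ we have $\tau_i-1=\zeta\exp(m\delta_i)-1$, which has an inverse of norm at most $p$. So $Q\hot M$ is acyclic. On $A_{H,m}\otimes M$, the operator $\tau_i-1$ is $\delta_i$ times an invertible power series in $\delta_i$.
\end{proof}

\subsection{Decompletion}\label{subsecDecomp}

The next result is an instance of the Tate-Sen method (\cite{BC08}); for torsors under rigid groups see also \cite[Theorem 6.5]{Heu}. We include a proof because we need a finite cover and a boundary.

\begin{prop}\label{propDecomp}
Let $V$ be small and let $r>1/(p-1)$ be rational. There exist $H$, $m$, an element $s\in\GG_r(R)$, and commuting $\Theta_1,\dots,\Theta_d\in\fg\otimes A_{H,m}$, such that $\rho(H)\subset\GG_r$ and
\begin{equation}\label{eqS}
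(h,\gamma)(s)=\exp(\gamma\Theta)\,s\,\rho(h)\qquad\text{for all }(h,\gamma)\in H\times m\Gamma.
\end{equation}
\end{prop}
\begin{proof}
\emph{Step (A).} Given $s$, put $u(h)=h(s)\rho(h)^{-1}s^{-1}$, so that $u(hh')=h(u(h'))u(h)$. Let $\epsilon\le p^{-r-4}$ be a power of $p$. Start with $s=1$, and take $H$ so small that $u(h)\in\GG_r$ and $|\log u(h)|\le\epsilon$ on $H$. By the BCH formula, $\log u$ is an additive cocycle up to an error of norm at most $p\epsilon^2$. By (T2), there is $x\in\fg\otimes R$ with
\[
|x|\le p\epsilon,\qquad|\log u(h)+h(x)-x|\le p^2\epsilon^2\quad(h\in H).
\]
Replacing $s$ by $\exp(x)s$ replaces $\epsilon$ by $p^3\epsilon^2$. The iteration converges to $s\in\GG_r(R)$ with $h(s)=s\rho(h)$.

\emph{Step (B).} We keep $H$ fixed. The constants implied by $O(\cdot)$ below are independent of $m$. The elements $u_i=\tau_i(s)s^{-1}$ are $H$-invariant and satisfy $\tau_j(u_i)u_j=\tau_i(u_j)u_i$. They tend to $1$ as $m$ becomes divisible. Write
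\[
\log u_i=\alpha_i+\beta_i,\qquad\alpha_i\in\fg\otimes A_{H,m},\quad\beta_i\in\fg\otimes Q.
\]
Let $\eta=\max|\beta_i|$, and let $\epsilon$ be a bound for all $|\alpha_i|$ and $|\beta_i|$.

Take logarithms in the relation between $u_i$ and $u_j$, and project to $\fg\otimes Q$. The terms that involve only $\alpha_i$ and $\alpha_j$ disappear, and we get
\[
(\tau_j-1)\beta_i-(\tau_i-1)\beta_j=O(\epsilon\eta).
\]
Put $x=-\sum_i(\tau_i-1)^{-1}\mathrm{pr}_{Q_i}(\beta_i)$. Then $x=O(\eta)$ and $\beta_j+(\tau_j-1)x=O(\epsilon\eta)$ for all $j$. Replacing $s$ by $\exp(x)s$ preserves Step (A), and changes $\log u_j$ into $\alpha_j+O(\epsilon\eta)$.

If $m$ was chosen so that $\epsilon$ is small, this iteration converges in $\GG_r(R)$. In the limit the $u_i$ have coefficients in $A_{H,m}$, and therefore they commute. We take $\Theta_i=m^{-1}\log u_i$.
\end{proof}

Put $\theta_i=s^{-1}\Theta_is\in\fg\otimes R$. The columns of $s^{-1}$ are a basis of the Sen module of $\rho$. So $\sum_i\theta_i\otimes d\log T_i$ is, up to sign, the geometric Sen morphism of \cite[Theorem 3.3.4]{RC1}. In particular it is independent of the choices, and $(k,\gamma)(\theta_i)=\rho(k)^{-1}\theta_i\rho(k)$ for $(k,\gamma)\in K'\times\Gamma$. We write $\fn_x$ for the span of the $\theta_i$ at a point $x$.

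\begin{dfn}
The tower is \emph{nondegenerate} if $\dim\fn_x=d$ at every point $x$. A small $V$ is \emph{good} if, for some basis $b_1,\dots,b_\ell$ of $\fg\cap M_\nu(\ZZ_p)$, the $R$-span of the $\theta_i$ has a basis
\[
b_i+\sum_{j>d}\lambda_{ij}b_j\quad(1\le i\le d),\qquad|\lambda_{ij}|\le1.
\]
\end{dfn}

Thus $V$ is good when $\fn_x$ stays in a standard affinoid chart of the Grassmannian. These charts are stable under $\GG_r$, because $\mathrm{Ad}(\GG_r)$ is congruent to $1$. Hence, if the tower is nondegenerate and $(r,K')$ is admissible, the good affinoids form a basis of $X_{K'}$. This basis is stable under passing to rational subsets.

\begin{prop}\label{propLocal}
Let $V$ be small and let $r\le r'$. Choose $s\in\GG_{r'}(R)$, $H$ and $m$ as in Proposition \ref{propDecomp}, with $m$ sufficiently divisible. Let $\delta_i$ be the derivation of $\mO(V_{H,m}\times\GG_r)$ given by left multiplication by $\Theta_i$.

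(1) We have $R\Gamma(V_{H,m},\mF_{r,1})\cong\Kos(\delta;\mO(V_{H,m}\times\GG_r))$, compatibly with restriction from $r$ to $r'$.

(2) Assume that $V$ is good. Then $\Spa\mA_{r,1}(V_{H,m})\cong V_{H,m}\times\DD_r^{\ell-d}$, where $\DD_r$ is the disc of radius $p^{-r}$. Restriction to $r'$ corresponds to the inclusion $\DD_{r'}\subset\DD_r$. If $r<r'$, it kills $H^i(V_{H,m},\mF_{r,1})$ for all $i>0$.
\end{prop}
\begin{proof}
(1) On $\Spa R\times\GG_r$, use the coordinate $z=sg$ in place of $g$. By (\ref{eqS}), $z$ is $H$-invariant and $\gamma(z)=\exp(\gamma\Theta)z$. By (T2), the $H$-cohomology of $R\hot\mO(\GG_r)$ is therefore $R^H\hot\mO(\GG_r)$, in the coordinate $z$. The group $m\Gamma$ acts on this space as in Lemma \ref{lemTate}, and that lemma gives (1).

(2) The $\Theta_i$ are conjugate to the $\theta_i$ under $\GG_r(R)$. So their span has a basis $\xi_i=b_i+\sum_{j>d}\lambda_{ij}b_j$ with $\lambda_{ij}\in A_{H,m}^\circ$. The $\xi_i$ commute. Consider the map over $V_{H,m}$
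\begin{equation}\label{eqCoord}
\DD_r^d\times\DD_r^{\ell-d}\to\GG_r,\qquad(x,y)\mapsto z=\exp(x\xi)\exp\Bigl(\sum_{j>d}y_jb_j\Bigr).
\end{equation}
The linear part of $\log z$ is an isometry. Its higher terms have Gauss norm at most $p^{1/(p-1)-r}\cdot p^{-r}<p^{-r}$. So (\ref{eqCoord}) is an isomorphism, and it restricts to an isomorphism for $r'$.

In these coordinates, the $\delta_i$ are obtained from the $\partial/\partial x_i$ by a matrix in $\GL_d(A_{H,m})$. The Koszul complex is thus the de Rham complex in the variables $x$. Its $H^0$ consists of the functions of $y$. A closed form of positive degree becomes exact on any smaller polydisc.
\end{proof}

\subsection{Construction of the tubes}\label{subsecTube}

We will use two elementary criteria. First, an \'etale map of separated rigid varieties over $C$ that is injective on classical points is an open immersion. Indeed, its diagonal is open and closed and contains all classical points, so the map is an \'etale monomorphism. Second, a map between flat adic spaces locally of finite type over $B_n$ is an open immersion, or an isomorphism, as soon as it is one modulo $t$.

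\begin{thm}\label{thmTube}
Assume that the tower is nondegenerate, and let $(r,K')$ be admissible.

(1) For good $V\subset X_{K'}$, the ring $\mA_{r,n}(V)$ is flat and topologically of finite type over $B_n$, with reduction $\mA_{r,1}(V)$. The spectra of these rings glue to an adic space $W_{r,K',n}$.

(2) The space $W_{r,K'}:=W_{r,K',1}$ is smooth over $X_{K'}$. Its fibre below $x\in\tilde X(C)$ is the polydisc $N_x\backslash\GG_r$, where $N_x=\exp(\fn_x\cap\fg_r)$. For open $H\subset K'$ we have $W_{r,H}=W_{r,K'}\times_{X_{K'}}X_H$.

(3) Let $(r',K')$ be admissible with $r<r'$. Then $W_{r',K',n}\to W_{r,K',n}$ is an open immersion. For good $V$ and $i>0$, the map $H^i(V,\mF_{r,n})\to H^i(V,\mF_{r',n})$ is zero.

(4) Let $r\ge1/(p-1)$ and $\rho(K')\subset\GG_r^\circ$. Let $W^\circ_{r,K',n}$ be the union of the $W_{r',K',n}$ as $r'$ decreases to $r$. Then
\begin{equation}\label{eqCoh}
R\Gamma(W^\circ_{r,K',n},\mO)\cong R\varprojlim_{r'>r}R\Gamma(X_{K'},\mF_{r',n}).
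\end{equation}
\end{thm}
\begin{proof}
\emph{Step (A): the case $n=1$.} Let $V$ be good, and put $V'=V_{H,m}$ and $W'=V'\times\DD_r^{\ell-d}$ as in Proposition \ref{propLocal}. Let $\Delta$ be the finite Galois group of $V'/V$. Then $\mA_{r,1}(V)=\mO(W')^\Delta$ is an affinoid algebra. Let $W=W'/\Delta$ be its spectrum.

We claim that the stabilizer $\Delta_v$ of a classical point $v\in V'$ acts trivially on $W'_v$. Choose a $C$-point $x$ of $\Spa R$ above $v$. By (\ref{eqCoord}), the coordinate $g$ at $x$ identifies $W'_v$ with $N_x\backslash\GG_r$. An element of $\Delta_v$ lifts to an element $\sigma=(k,\gamma)$ that fixes $x$, and it acts on $W'_v$ by $g\mapsto\rho(k)^{-1}g$. Apply (\ref{eqS}) to $\sigma^j$, with $j$ sufficiently divisible, and evaluate at $x$. This gives $\rho(k)^{-j}=\exp(j\gamma\theta(x))$. Hence $\log\rho(k)\in\fn_x$, so $\rho(k)\in N_x$, and the claim follows.

Let $w\in W'_v$ be a classical point. By the claim, we can average the coordinates $y-y(w)$ over $\Delta_v$ without changing them on $W'_v$. Thus $\hat\mO_{W',w}=\hat\mO_{V',v}[[y']]$ with $\Delta_v$-invariant coordinates $y'$. Taking invariants shows that $W\to V$ is smooth. It also shows that the finite map $W'\to W\times_VV'$ is an isomorphism on completed local rings. By the claim this map is bijective on classical points. Therefore
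\begin{equation}\label{eqBC}
W'=W\times_VV'.
\end{equation}

The same $s$ serves for every rational subset of $V$. So the formation of $W$ commutes with rational localization, and the spaces $W$ glue. Dividing (\ref{eqBC}) by subgroups of $\Delta$ completes the proof of (2).

The map $W_{r',K'}\to W_{r,K'}$ is \'etale and injective on each fibre, because $\exp(\fn_x\cap\fg_r)\cap\GG_{r'}=\exp(\fn_x\cap\fg_{r'})$. So it is an open immersion. The vanishing in (3) follows from Proposition \ref{propLocal}(2) by taking $\Delta$-invariants. Averaging over $\Delta$ also shows that $\mA_{r,1}(V)\to\mA_{r',1}(V)$ has dense image.

\emph{Step (B): lifting to $B_n$.} The vanishing in (3) follows by induction on $n$, using the exact sequence in (T1) and an intermediate radius.

Choose $r_0$ with $1/(p-1)<r_0<r$. The obstruction to lifting an element of $\mA_{r_0,1}(V)$ lies in $H^1(V,\mF_{r_0,n-1})$, so it dies at radius $r$. Hence $\mA_{r,n}(V)\to\mA_{r,1}(V)$ has dense image. A small perturbation of a system of affinoid generators is again such a system. We can therefore find $f_1,\dots,f_k\in\mA_{r,n}(V)$ whose reductions are affinoid generators.

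Power-boundedness is insensitive to nilpotent thickenings. So the $f_i$ are power-bounded in $\BB_n(R)\hot\mO(\GG_r)$, and they define a map $B_n\langle Z_1,\dots,Z_k\rangle\to\mA_{r,n}(V)$. In particular the sequence
\begin{equation}\label{eqAn}
0\to\mA_{r,n-1}(V)\xrightarrow{t}\mA_{r,n}(V)\to\mA_{r,1}(V)\to0
\end{equation}
is exact. By induction on $n$, the map from $B_n\langle Z_1,\dots,Z_k\rangle$ is surjective. It follows that $\mA_{r,n}(V)/t=\mA_{r,1}(V)$. Multiplication by $t^{n-1}$ embeds this quotient in $\mA_{r,n}(V)$, which means that $\mA_{r,n}(V)$ is flat over $B_n$. The gluing in (1) and the open immersion in (3) now follow from the case $n=1$.

\emph{Step (C): cohomology.} Let $\lambda$ be the projection from the pro-Kummer \'etale site of $X_{K'}$ to its analytic site. By (1) and Tate acyclicity,
\[
R\Gamma(W_{r',K',n},\mO)=R\Gamma(X_{K'},\lambda_*\mF_{r',n}).
\]
The cone of $\lambda_*\mF_{r',n}\to R\lambda_*\mF_{r',n}$ lies in degrees $[1,d]$. By (3), any strict shrinking of the radius kills its cohomology sheaves. Such a shrinking is a composite of $d$ strict shrinkings, so it induces the zero map on the cones. Passing to the limit gives (4).
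\end{proof}

\begin{rmk}\label{rmkFunct}
The tubes are functorial in the tower and in the group, and $\GG_r$ acts on $W_{r,K',n}$ by right translation. Conjugating $\rho$ changes the norm on $\fg$. If this makes the group $\GG_r$ larger, the map of tubes is an open immersion, by the fibrewise argument of Step (A).
\end{rmk}

\subsection{Degenerate towers}\label{subsecDeg}

Here a stack is the quotient of a smooth groupoid in flat adic spaces locally of finite type over $B_n$. Its coherent cohomology is that of the nerve of the groupoid.

\begin{thm}\label{thmStack}
For any tower, any $r\ge1/(p-1)$ and any open $K'$ with $\rho(K')\subset\GG_r^\circ$, there is a canonical stack $W^\circ_{r,K',n}$ with the following properties.

(1) It agrees with the space of Theorem \ref{thmTube} if the tower is nondegenerate. Modulo $t$ it is smooth over $X_{K'}$, with fibres $[T_x\backslash\GG_r^\circ]$. Here $T_x=\{v\in\GG_a^d:|v\theta(x)|<p^{-r}\}$ acts through $v\mapsto\exp(v\theta(x))$.

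(2) The formula (\ref{eqCoh}) holds.

(3) The following are equivalent: (a) the tower is nondegenerate; (b) $W^\circ_{r,K',1}$ is a rigid variety; (c) $X_{K'}$ is covered by small affinoids over which the derived locally analytic vectors of $\hat\mO$ are concentrated in degree $0$.
\end{thm}
\begin{proof}
(1) Cover $X$ by finitely many charts $U_a$. For $\mathbf a=(a_0,\dots,a_k)$, let $U_{\mathbf a}=\bigcap_iU_{a_i}$. Over $U_{\mathbf a}$, form the product of $\tilde X$ with the $k+1$ towers of $p$-power roots of the coordinates of these charts. This is a $K\times\ZZ_p^{d(k+1)}$-torsor. It is nondegenerate, since the Sen morphism of a toric tower is an isomorphism.

Represent each factor $\ZZ_p$ by $x\mapsto\left(\begin{smallmatrix}1&p^jx\\0&1\end{smallmatrix}\right)$. The group of radius $r'$ is then the product of $\GG_{r'}$ with discs of radius $p^{j-r'}$. As $r'$ decreases to $r$ and $j$ tends to infinity, the tubes of level $K'\times\ZZ_p^{d(k+1)}$ increase through open immersions (Remark \ref{rmkFunct}). Their union $W_{\mathbf a}$ carries an action of $\GG_a^{d(k+1)}$.

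We claim that adjoining a toric tower to a nondegenerate tower in this way replaces the tube by a $\GG_a^d$-torsor over it. Fix the radii of the old factors and a good affinoid $V$. If the radius of the new factor is large, then $V$ is good for the product, with the same $b_1,\dots,b_d$. The new factor is central. So in the coordinates (\ref{eqCoord}), the new tube is the product of the old one with the new polydisc, which acts by translation. The torsor property descends to $V$ by (\ref{eqBC}), and lifts to $B_n$ by flatness. Letting the new radius tend to infinity proves the claim.

Consequently the simplicial space $[k]\mapsto\coprod_{\mathbf a}W_{\mathbf a}$ is the nerve of a smooth groupoid, because its Segal maps are maps of torsors. We define $W^\circ_{r,K',n}$ to be its quotient. Over $U_a$ this quotient is $[W_a/\GG_a^d]$. The claim also shows that adding charts does not change the quotient, and that we recover the previous space in the nondegenerate case. By Theorem \ref{thmTube}(2), the fibres of $W_a$ are $T_x\backslash(\GG_r^\circ\times\GG_a^d)$. This proves (1).

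(2) Let $\mF_{\mathbf a,r',j}$ be the sheaf $\mF_{r',n}$ of the product tower. Step (C) above gives
\[
R\Gamma(W_{\mathbf a},\mO)\cong R\varprojlim_{r',j}R\Gamma(U_{\mathbf a}\times_XX_{K'},\mF_{\mathbf a,r',j}),
\]
functorially in $\mathbf a$. For fixed $r'$ and $j$, the sheaves $\mF_{\mathbf a,r',j}$ form the \v Cech complex of $\mF_{r',n}$ for a family of polydisc torsors over the $U_a$. These torsors have sections locally in the pro-Kummer \'etale topology. So the augmented \v Cech complex is locally contractible. Totalizing gives (\ref{eqCoh}).

(3) The stabilizers in $[T_x\backslash\GG_r^\circ]$ are the kernel of $v\mapsto v\theta(x)$, so (a) and (b) are equivalent. Theorem \ref{thmTube}(3) shows that (a) implies (c).

Suppose that the tower is degenerate over a small $V$. The $\Theta_i$ are defined at finite level. So there is a relation $\sum_ia_i\theta_i=0$ above a classical point of $V$, say with $a_1\ne0$. Consider the class of the cocycle $(k,\gamma)\mapsto\gamma_1$ in $H^1(V,\hat\mO)$. In the Koszul complex of Proposition \ref{propLocal}(1) it is the constant cocycle $(1,0,\dots,0)$. If it died at some radius and level, there would be a function $F$ with $\delta_1F=1$ and $\delta_iF=0$ for $i>1$. Above our point we would get $0=\sum_ia_i\delta_iF=a_1$, a contradiction. So (c) fails.
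\end{proof}

\section{Grothendieck-Messing theory}\label{secGM}

In this section we relate the tubes to periods.

Subsection \ref{subsecPeriod} embeds the tubes of an arithmetic tower in a period space. In Subsection \ref{subsecLogDR} we define analytic logarithmic de Rham stacks and pass to the limit. Subsection \ref{subsecHomog} compares the period space with the homogeneous period domain. Subsection \ref{subsecShimura} specializes to Shimura varieties.

\subsection{Period spaces}\label{subsecPeriod}

\begin{notation}
A tower is \emph{arithmetic} if it satisfies three conditions. The triple $(X,D,\tilde X)$ is defined over a finite extension $L$ of $\QQ_p$. The group $\rho(K)$ is open in $G(\QQ_p)$ for an algebraic subgroup $G\subset\GL_\nu$. The geometric monodromy of $\rho$ along $D$ is unipotent.

We write $X_n$ and $X_{H,n}$ for the base changes of the $L$-models to $B_n$. We use only charts defined over finite extensions of $L$, and we put $\partial_i=T_i\,\partial/\partial T_i$. These derivations extend uniquely along Kummer \'etale maps.
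\end{notation}

\begin{thm}[{\cite{LZ}, \cite[\S2.3, Theorems 3.2.3, 3.2.4, 3.2.12, \S3.4]{DLLZ2}}]\label{thmRH}
Let $\mathbb{O}_n$ be the quotient $\Fil^0/\Fil^n$ of $\mO\BB_{\dR,\log}$, with its $t$-connection $t\nabla$.

(1) For small $V$ we have $\mathbb{O}_n(R)=\BB_n(R)[w_1,\dots,w_d]$. The $w_i$ are fixed by $K'$, we have $\gamma(w)=w-\gamma$, and $t\nabla_{\partial_i}=\partial/\partial w_i$.

(2) For an arithmetic tower, the quotient $\Fil^0/\Fil^n$ of $\mathcal{RH}_{\log}$ is an exact tensor functor from representations of $G$ to vector bundles on $X_n$ with an integrable logarithmic $t$-connection that is nilpotent modulo $t$. After tensoring with $\mathbb{O}_n$, it is horizontally isomorphic to the functor of associated local systems.
\end{thm}

\begin{construction}
Let $\mE_n\to X_n$ be the right $G$-torsor defined by this functor, and let $\mE_{H,n}$ be its pull-back to $X_{H,n}$. Over a chart, the operators $\delta_i=t\nabla_{\partial_i}$ are commuting locally nilpotent derivations of its coordinate ring. So $\GG_a^d$ acts on $\mE_{H,n}$ by $\exp(v\delta)$, and the action commutes with $G$.

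To make this action intrinsic, let $I$ be the augmentation ideal in the sheaf of logarithmic principal parts, which is locally $\mO[[x_1,\dots,x_d]]$. Modulo $t^n$, the Rees algebra $\bigoplus_{k\in\ZZ}I^kt^{-k}$ is locally a polynomial ring in the $v_i=x_i/t$. Its analytic spectrum is a groupoid $\mathcal D_n\rightrightarrows X_n$. The Taylor isomorphism is an action of $\mathcal D_n$ on $\mE_{H,n}$, and in a chart it is the action above. The \emph{period space} is
\[
\sH_{H,n}=[\mE_{H,n}/\mathcal D_n],\qquad\sH_n=\sH_{K,n}.
\]
\end{construction}

The comparison isomorphism is a horizontal $\mathbb{O}_n$-point $c$ of $\mE_{K',n}$ over $\tilde X$, and $k(c)=c\rho(k)$. Over a small $V$, let $c_0\in\mE_{K',n}(\BB_n(R))$ be its value at $w=0$. Horizontality says that $c=w\cdot c_0$. Since $c$ is $\Gamma$-invariant, we obtain
\begin{equation}\label{eqC}
(k,\gamma)(c_0)=\gamma\cdot c_0\,\rho(k)\qquad\text{for }(k,\gamma)\in K'\times\Gamma.
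\end{equation}
A change of chart replaces $c_0$ by another value of $c$, which lies in the same $\GG_a^d$-orbit. For $n=1$ this is the Higgs-Tate torsor description of the Simpson correspondence (\cite{AGT}).

\begin{thm}\label{thmPeriod}
For an arithmetic tower there is a canonical open immersion $W^\circ_{r,K',n}\hookrightarrow\sH_{K',n}$. If the tower is nondegenerate, the same holds for $W_{r,K',n}$. These maps are compatible with changes of $r$, $K'$ and $n$.
\end{thm}
\begin{proof}
Assume first that the tower is nondegenerate, and let $V$ be good. We construct a $\GG_a^d$-stable open subspace $\mE^{(r)}_n\subset\mE_{K',n}|_V$ which is a $\GG_a^d$-torsor over $\Spa\mA_{r,n}(V)$.

\emph{Step (A): the case $n=1$.} The action on frames is $v\cdot e=\exp(v\vartheta)e$, where the $-\vartheta_i$ are the components of the Higgs field. Take $s$, $V'=V_{H,m}$, $W'$ and $\Delta$ as in the proof of Theorem \ref{thmTube}, and put $e=c_0s^{-1}$. By (\ref{eqS}) and (\ref{eqC}), $e$ is $H$-invariant and
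\[
\gamma(e)=\exp(\gamma\vartheta)\,e\,\exp(-\gamma\Theta).
\]
Apply Lemma \ref{lemTate} to the commuting operators $f\mapsto f\Theta_i-\vartheta_if$ on maps from the trivial bundle to the Higgs bundle of $\rho$. After enlarging $m$, we find that $e$ is a section of $\mE_1$ over $V'$ and that $\vartheta_ie=e\Theta_i$. So $e$ identifies $\mE_1|_{V'}$ with $V'\times G$, and $v$ acts by left multiplication by $\exp(v\Theta)$. In particular the $\Theta_i$ are nilpotent.

Consider the map over $V'$
\[
\phi:\GG_a^d\times W'\to V'\times G,\qquad(v,y)\mapsto\exp(v\Theta)\exp\Bigl(\sum_{j>d}y_jb_j\Bigr).
\]
It is \'etale along $v=0$ by (\ref{eqCoord}), hence \'etale everywhere by equivariance. Suppose that $\phi(v,y)=\phi(0,y')$. Then the unipotent matrix $\exp(v\Theta)$ lies in $\GG_r$, so its logarithm $v\Theta$ lies in $\fg_r$. By (\ref{eqCoord}) we get $v=0$ and $y=y'$. Thus $\phi$ is an open immersion.

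The image of $\phi$ is the union of the $\GG_a^d$-orbits of the points $c_0(x)g=e\,s(x)g$, for $(x,g)\in\Spa R\times\GG_r$. The projection to $W'$ sends such a point to the image of $(x,g)$ in $W'$. By (\ref{eqC}), the image of $\phi$ is therefore $\Delta$-stable, and the projection is $\Delta$-equivariant. Averaging the coordinates $v$ over $\Delta$ makes them invariant. Dividing by $\Delta$, we obtain an open subspace
\[
\mE_1^{(r)}\cong\GG_a^d\times\Spa\mA_{r,1}(V)\quad\text{of}\quad\mE_{K',1}|_V.
\]

\emph{Step (B): general $n$.} Let $\mE^{(r)}_n$ be the corresponding open subspace of $\mE_{K',n}$. The complex $\Kos(\delta;\mO(\mE^{(r)}_n))$ is filtered by the powers of $t$. Since $\mE_1^{(r)}$ is quasi-Stein, the graded pieces are the de Rham complex of entire functions on $\GG_a^d$ with coefficients in $\mA_{r,1}(V)$. So the complex has no cohomology in positive degrees. Its groups $S_n=\mO(\mE_n^{(r)})^{\delta=0}$ fit into exact sequences $0\to S_{n-1}\to S_n\to S_1\to0$.

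An element $f\in S_n$ is $\GG_a^d$-invariant. By (\ref{eqC}), the function $g\mapsto f(c_0g)$ lies in $\mA_{r,n}(V)$, and it is independent of the chart. The resulting continuous map $S_n\to\mA_{r,n}(V)$ is an isomorphism for $n=1$ by Step (A). By (\ref{eqAn}) and induction, it is an isomorphism for all $n$. Its inverse defines an invariant map $q:\mE^{(r)}_n\to\Spa\mA_{r,n}(V)$.

Since $H^1$ vanishes, there are functions $v_j$ on $\mE_n^{(r)}$ with $\delta_jv_j=1$ and $\delta_iv_j=0$ for $i\ne j$. The equivariant map $(v,q)$ to $\GG_a^d\times\Spa\mA_{r,n}(V)$ is an isomorphism modulo $t$, hence an isomorphism. So $q$ is a torsor. The open subspaces $\mE_n^{(r)}$ and the maps $q$ are canonical. They glue, and they identify $W_{r,K',n}$ with an open substack of $\sH_{K',n}$.

\emph{Step (C): degenerate towers.} The argument so far used only the torsor $\mE_n$, its $t$-connection and the point $c$. A toric tower carries such data too: take $X_n\times\GG_a^d$ with coordinates $u_i$, the operators $\delta_i=t\partial_i-\partial/\partial u_i$, and $c=-w$. So Steps (A) and (B) apply to the product towers in the proof of Theorem \ref{thmStack}. The period space of such a product is a $\GG_a^{d(k+1)}$-torsor over $\sH_{K',n}|_{U_{\mathbf a}}$. The space $W_{\mathbf a}$ is open in it, equivariantly and functorially in $\mathbf a$. Passing to the quotients gives the theorem.
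\end{proof}

\subsection{Analytic logarithmic de Rham stacks}\label{subsecLogDR}

From now on we work with the Tate stacks of \cite{RC3}, as recalled in \cite[\S2]{J1}. The stack $Y^{\dR}$ is the sheafification of $A\mapsto Y(A^{\dagger\text{-red}})$, and $Y^{\dR/Z}=Y^{\dR}\times_{Z^{\dR}}Z$. We use the following facts.

(D1) The functor $(-)^{\dR}$ commutes with finite limits, and $Y=Y^{\dR/Z}$ for an \'etale map $Y\to Z$ of rigid varieties (\cite[Theorem 2.6.5]{J1}).

(D2) An inequality $|f|\le1$ holds on a bounded ring if and only if it holds on its $\dagger$-reduction (\cite[Proposition 2.6.16]{RC3}).

(D3) A descendable map of bounded rings, with the induced analytic structure on the target, gives a $!$-surjection (\cite[\S2.3]{J1}). Quotients by nilpotent ideals are descendable. So are sequential colimits of ring maps that have linear retractions (\cite[Lemma 11.22]{BS}).

\begin{dfn}
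A map $Y\to Z$ of Tate stacks is \emph{$\dagger$-\'etale} if $Y\to Y^{\dR/Z}$ is an isomorphism. It is \emph{infinitesimal} if it is a $!$-surjection and $Y^{\dR/Z}\to Z$ is an isomorphism.
\end{dfn}

\begin{lem}\label{lemFormal}
(1) Given $Y\to Y'\to Z$, the map $Y\to Y^{\dR/Z}\times_{Y'^{\dR/Z}}Y'$ is an isomorphism if and only if $Y\to Y'$ is $\dagger$-\'etale.

(2) Both classes of maps are stable under composition and base change. Both can be tested after base change along a $!$-surjection. In particular, for maps over $B_n$ they can be tested modulo $t$.

(3) An intersection of Weierstrass domains in an affinoid Tate stack is $\dagger$-\'etale over it. A $!$-surjection of affinoid Tate stacks that is injective on points with values in $\dagger$-reduced rings is infinitesimal.
\end{lem}
\begin{proof}
We have $Y^{\dR/Y'}=Y^{\dR/Z}\times_{Y'^{\dR/Z}}Y'$. This gives (1) and the stability under composition. By (D1), the formation of $Y^{\dR/Z}$ commutes with base change in $Z$. Together with (D3), this gives the rest of (2).

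By (D2), the first assertion of (3) holds before sheafification, and sheafification is left exact. In the second assertion, $Y^{\dR/Z}\to Z$ is a monomorphism through which a $!$-surjection factors.
\end{proof}

The next definition is the overconvergent version of the one in \cite[\S2.7]{J1}.

\begin{construction}
In a chart, consider the subring $\mO\{x_1,\dots,x_d\}^\dagger$ of the logarithmic principal parts, formed by the series that converge on some polydisc. The $\partial_i$ are bounded operators. So this subring contains the Taylor series $\exp(x\partial)f$ of every function $f$. It also contains the coordinates $x'_j$ of any other chart, since the logarithmic derivatives $\partial_iT'_j/T'_j$ are functions. Hence the subring is independent of the chart.

Its spectrum is a groupoid $\Delta^\dagger_{\log}\rightrightarrows X_n$, which is locally the action of $(\GG_a^\dagger)^d$ by $\exp(x\partial)$. By the same boundedness, $\Delta^\dagger_{\log}$ acts on each $X_{H,n}$ and on every $G$-torsor with an integrable logarithmic connection. We put
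\[
X^{\dR}_{H,\log}=[X_{H,n}/\Delta^\dagger_{\log}],\qquad X^{\dR}_{\log}=X^{\dR}_{K,\log},\qquad\tilde X^{\dR}_{\log}=\varprojlim_HX^{\dR}_{H,\log}.
\]
Away from $D$, the stack $X^{\dR}_{H,\log}$ is the usual analytic de Rham stack relative to $B_n$, by \cite[Theorem 2.6.5]{J1}.

The formula $x=tv$ defines a map $\mathcal D_n\to\Delta^\dagger_{\log}$. It induces $\sH_n\to X^{\dR}_{\log}$, and $\sH_{H,n}=\sH_n\times_{X^{\dR}_{\log}}X^{\dR}_{H,\log}$. For a stack $Y$ over $X^{\dR}_{H,\log}$, such as a tube of level $H$, we write $Y^{\dR}_{\log}=Y^{\dR/X^{\dR}_{H,\log}}$.
\end{construction}

For a nondegenerate tower, put $\tilde X^{\la}_n=\varprojlim_{r,H}W_{r,H,n}$ and $\tilde X^{\sm}=\varprojlim_HX_H$. Over a good affinoid, $\tilde X_n^{\la}$ is affinoid. By Theorem \ref{thmTube}(3), its ring of functions is the complex of derived locally analytic vectors of $\BB_n$.

\begin{thm}\label{thmLimit}
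Let the tower be arithmetic and nondegenerate. Then $\tilde X_1^{\la}$ has the analytic structure induced from $\tilde X^{\sm}$. The map $\tilde X^{\la}_n\to\tilde X^{\dR}_{\log}$ is infinitesimal, and the map $\tilde X^{\la}_n\to\sH_n\times_{X^{\dR}_{\log}}\tilde X^{\dR}_{\log}$ is $\dagger$-\'etale. Consequently
\[
\tilde X^{\la}_n\cong\tilde X^{\dR}_{\log}\times_{(\sH_n)^{\dR}_{\log}}\sH_n.
\]
\end{thm}
\begin{proof}
By Lemma \ref{lemFormal}(2) we may assume $n=1$, and we may work over a good $V\subset X_{K'}$. Let $(r,K')$ be admissible and let $r'>r$. Choose $H$, $m$ and coordinates $y$ that serve for both radii, as in Proposition \ref{propLocal}. Let $f\in\mA_{r,1}(V)$ be power-bounded, and let $a\in A^\circ_{H,m}$ be its value at $y=0$. Then
\begin{equation}\label{eqSmall}
|f-a|\le p^{r-r'}\quad\text{on }V_{H,m}\times\DD_{r'}^{\ell-d}.
\end{equation}
The product of the conjugates of $f-a$ under $\Gamma/m\Gamma$ is thus topologically nilpotent on $W_{r',H}|_V$. It is a monic polynomial in $f$ over $\mO(V_H)^\circ$. So $f$ is integral over the subring generated by $\mO(V_H)^\circ$ and the topologically nilpotent elements. This proves the assertion on analytic structures.

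Each map $\mO(V_H)\to\mA_{r',1}(V_H)$ has a continuous linear retraction: evaluate at $y=0$ and average. By (D3), $\tilde X_1^{\la}\to\tilde X^{\sm}$ is a $!$-surjection.

By (\ref{eqSmall}), the function $f\otimes1-1\otimes f$ has norm at most $p^{r-r'}$ on the fibre square of $W_{r',H}|_V$ over $V_H$. As $r'$ is arbitrary, it is $\dagger$-nilpotent on $\tilde X_1^{\la}\times_{\tilde X^{\sm}}\tilde X_1^{\la}$. Apply this to affinoid generators of the rings $\mA_{r,1}(V_H)$, for all admissible $(r,H)$. We see that $\tilde X_1^{\la}\to\tilde X^{\sm}$ is injective on $\dagger$-reduced points. So it is infinitesimal, by Lemma \ref{lemFormal}(3). The map $\tilde X^{\sm}\to\tilde X^{\dR}_{\log}$ is locally a $(\GG_a^\dagger)^d$-torsor, so it is infinitesimal as well. Hence so is the composite.

The open subspace $W_{r',H}|_V\subset W_{r,H}|_V$ is a Weierstrass domain. Indeed, it is the locus where the coefficients of the characteristic polynomials of the $y_j/p^{r'}$ under $\Gamma/m\Gamma$ have absolute value at most $1$. Therefore $\tilde X_1^{\la}$ is locally an intersection of Weierstrass domains in $W_{r,K'}\times_{X_{K'}}\tilde X^{\sm}$. The latter is open in $\sH_1\times_X\tilde X^{\sm}$ by Theorem \ref{thmPeriod}. This open immersion is $\dagger$-\'etale, as we see from (D1) after pulling back to $\mE_1$. The second map of the theorem is thus $\dagger$-\'etale, by Lemma \ref{lemFormal}(2) and (3). The final formula follows from Lemma \ref{lemFormal}(1).
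\end{proof}

\subsection{Homogeneous period domains}\label{subsecHomog}

\begin{notation}
Let the tower be arithmetic and de Rham, with $G$ connected reductive. Let $\mathcal G_{\dR}$ be its filtered $G$-torsor with logarithmic connection (\cite[Theorem 3.2.12]{DLLZ2}), and let $\fg_{\dR}$ be the adjoint bundle. We assume that the filtration has constant type $\mu^{-1}$, with $\mu$ defined over $L$.

Let $P_\mu=M_\mu N_\mu$ be the parabolic on which $\mathrm{Ad}\,\mu(t)$ has a limit as $t\to0$, and let $P_\mu^{\std}$ be its opposite. The filtration is a reduction $\mathcal P_{\dR}$ of $\mathcal G_{\dR}$ to $P_\mu^{\std}$. Equivalently, it is a section of $\mathcal G_{\dR}\times^G\Fl$, where $\Fl=G/P_\mu^{\std}$. The covariant derivative of this section is the Kodaira-Spencer map
\[
\KS:T_X(-\log D)\to\fg_{\dR}/\Fil^0.
\]
\end{notation}

We recall the degeneration of $G$ from \cite[\S2.4]{DG}. There is a smooth quasi-affine scheme $\Vin$ over the $t$-line, with commuting left and right actions of $G$ and a section $\mathfrak s$. Its fibres are homogeneous under $G\times G$. Over $t\ne0$ it is $G$, and $\mathfrak s(t)=\mu(t)$. At $t=0$, the relation $a\,\mathfrak s(0)=\mathfrak s(0)\,b$ holds exactly when $(a,b)\in P_\mu^{\std}\times_{M_\mu}P_\mu$. So the special fibre is $\Per$. The map
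\[
\Per\to\Fl,\qquad a\,\mathfrak s(0)\,b\mapsto aP_\mu^{\std}
\]
is smooth, and its fibre over the origin is $N_\mu\backslash G$. We write $\Vin_n$ for the base change to $B_n$, and $\Vin_n^{\dR}$ for its de Rham stack relative to $B_n$.

\begin{construction}\label{consPsi}
For a de Rham tower, $\mathcal{RH}_{\log}$ is the tensor product of the filtered connection with $B_{\dR}$. So $\mE_n$ is the base change to $B_n$ of the Rees torsor of $\mathcal G_{\dR}$. A point of the Rees torsor can be written as $\beta\mu(t)b$ with $\beta\in\mathcal P_{\dR}$ and $b\in G$. Here $(\beta a,b)$ is identified with $(\beta,a_tb)$ for $a\in P_\mu^{\std}$, where $a_t=\mu(t)^{-1}a\mu(t)$ extends to $t=0$.

Since $a\,\mathfrak s(t)=\mathfrak s(t)\,a_t$, the formula $(\beta,b)\mapsto(\beta,\mathfrak s(t)b)$ defines a map from the Rees torsor to $\mathcal G_{\dR}\times^G\Vin$. For $t\ne0$ it is the identity of $\mathcal G_{\dR}$. By density it respects the $t$-connections. Passing to quotients, we obtain
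\[
\psi:\sH_n\to\mV_n:=[(\mathcal G_{\dR}\times^G\Vin_n)/\Delta^\dagger_{\log}]=X^{\dR}_{\log}\times_{BG}[G\backslash\Vin_n].
\]
Together with Theorem \ref{thmPeriod}, this gives the period maps $W_{r,K',n}\to[G\backslash\Vin_n]$.
\end{construction}

In a frame $\beta\mu(t)$, the Higgs field is $\KS$, viewed in the subspace of $\Lie N_\mu$ of weight one for $\mu$. Step (A) of the proof of Theorem \ref{thmPeriod} gives $\theta_i=c_0^{-1}\vartheta_ic_0$, and this part of it does not use nondegeneracy. So the tower is nondegenerate exactly when $\KS$ is injective on every fibre. This is in agreement with Howe's computation of the Sen morphism (\cite{How}).

\begin{thm}\label{thmGM}
Let the tower be de Rham and nondegenerate. Let $(Y,Y')$ be either $(W_{r,K',n},(W_{r,K',n})^{\dR}_{\log})$ for an admissible pair $(r,K')$, or $(\tilde X^{\la}_n,\tilde X^{\dR}_{\log})$. There is a canonical commutative square
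\[
\begin{tikzcd}
Y\arrow[r]\arrow[d]&{[G\backslash\Vin_n]}\arrow[d]\\
Y'\arrow[r]&{[G\backslash\Vin_n^{\dR}]}.
\end{tikzcd}
\]
It is Cartesian if and only if $\KS$ is an isomorphism. In that case $\mu$ is minuscule.
\end{thm}
\begin{proof}
Let $Z$ be $X^{\dR}_{K',\log}$ in the first case and $\tilde X^{\dR}_{\log}$ in the second. Then $Y'=Y^{\dR/Z}$, by definition in the first case and by Theorem \ref{thmLimit} in the second. Put $\mV_Z=\mV_n\times_{X^{\dR}_{\log}}Z$. By (D1),
\[
\mV_Z^{\dR/Z}=Z\times_{BG}[G\backslash\Vin_n^{\dR}].
\]
So applying $(-)^{\dR/Z}$ to $Y\to\mV_Z$ gives the square. By Lemma \ref{lemFormal}, the square is Cartesian if and only if $Y\to\mV_Z$ is $\dagger$-\'etale, and we may assume $n=1$.

Let $\mathcal B=[(\mathcal G_{\dR}\times^G\Fl)/\Delta^\dagger_{\log}]$. The Hodge filtration gives a map $h:X\to\mathcal B$, and we have a commutative square over $X^{\dR}_{\log}$
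\begin{equation}\label{eqHodge}
\begin{tikzcd}
\sH_1\arrow[r,"\psi"]\arrow[d]&\mV_1\arrow[d]\\
X\arrow[r,"h"]&\mathcal B.
\end{tikzcd}
\end{equation}
Pull $h$ back along $X\to X^{\dR}_{\log}$. Over a chart $U$, we get the map $U\times(\GG_a^\dagger)^d\to\mathcal G_{\dR}\times^G\Fl$ that transports the Hodge filtration by the Taylor isomorphism. It extends to the product of $U$ with a small polydisc. Its relative differential along the zero section is $\pm\KS$.

Suppose that $\KS$ is an isomorphism. By Griffiths transversality $\Fil^{-1}\fg_{\dR}=\fg_{\dR}$, so $\mu$ is minuscule. Then $\exp(v\vartheta)$ runs isomorphically through $N_\mu$, and therefore
\[
\sH_1=\mathcal P_{\dR}\times^{P_\mu^{\std}}(N_\mu\backslash G).
\]
This says that (\ref{eqHodge}) is Cartesian. After shrinking the polydisc, the extended map above is \'etale. Since $(\GG_a^\dagger)^d$ is an intersection of Weierstrass domains, $h$ is $\dagger$-\'etale. Hence so is $\psi$. By Theorems \ref{thmPeriod} and \ref{thmLimit}, so is $Y\to\mV_Z$.

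Conversely, suppose that $Y\to\mV_Z$ is $\dagger$-\'etale. Let $x\in X(C)$, and choose $y\in Y(C)$ above it. The fibre of $\mV_Z\to Z$ through the image of $y$ is a copy of $\Per$. A tangent vector to this fibre at the image of $y$ defines a $C[\epsilon]/\epsilon^2$-point of $Y^{\dR/\mV_Z}=Y$. The image of this point in $X$ is a tangent vector to the fibre $(\GG_a^\dagger)^d$ of $X\to X^{\dR}_{\log}$. By (\ref{eqHodge}), $\pm\KS$ sends it to the projection to $\Fl$ of the given vector. Since $\Per\to\Fl$ is smooth, $\KS$ is surjective at $x$. It is injective at $x$ by nondegeneracy.
\end{proof}

\subsection{Shimura varieties}\label{subsecShimura}

We use the notation of \cite[\S3]{J1}. Fix a neat level $K^pK_{p,0}$ and a smooth toroidal compactification $X$ whose boundary has strict normal crossings. Let $\tilde X\to X$ be the tower of levels at $p$, and let $\rho$ come from a faithful representation of $G^c$. This tower is arithmetic and de Rham (\cite[\S5]{DLLZ2}). Its Kodaira-Spencer map is an isomorphism (\cite[\S3.1]{J1}), so it is nondegenerate. We write $\mathcal M_{\dR}$ for the Levi quotient of $\mathcal P_{\dR}$, and $R\Gamma(K^p,\QQ_p)$ for completed cohomology.

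\begin{cor}\label{corShimura}
For any Shimura datum, the following hold.

(1) For admissible $(r,K')$, the tube $W_{r,K'}$ is a quasi-compact open subspace of the analytification of the algebraic variety $\mathcal M_{\dR}\times^{M_\mu^c}(N_\mu\backslash G^c)$ over $X_{K'}$.

(2) The squares of Theorem \ref{thmGM} are Cartesian over the whole toroidal compactification, for all $n$. We have $\tilde X_1^{\la}=\mX^{\mathrm{tor},\la}_{K^p}$, and its period map is the one of \cite{J1}.

(3) If $\rho(K')\subset\GG_r^\circ$, then
\[
R\Gamma(W^\circ_{r,K',n},\mO)\cong R\varprojlim_{r'>r}R\Gamma\bigl(K',R\Gamma(K^p,\QQ_p)\hot B_n\hot\mO(\GG_{r'})\bigr).
\]
\end{cor}
\begin{proof}
Part (1) follows from Theorem \ref{thmPeriod} and the computation of $\sH_1$ in the proof of Theorem \ref{thmGM}.

The first assertion of (2) is Theorem \ref{thmGM}. The stack $\mX^{\mathrm{tor},\la}_{K^p}$ is the relative spectrum of the locally analytic vectors over $\tilde X^{\sm}$. So it equals $\tilde X_1^{\la}$, by Theorem \ref{thmLimit}.

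The period map of \cite[\S3.4]{J1} records the Hodge filtration, the Hodge-Tate filtration, and the comparison of their graded pieces. Modulo $t$, the isomorphism $c$ carries the Hodge-Tate filtration to the increasing filtration $\bigoplus_{j\le i}\mathrm{gr}^j$ of the Higgs bundle, and it induces that comparison. So the two period maps agree over $\Spa R$. Both are given by subbundles and isomorphisms of bundles over the ring of locally analytic vectors, which injects into $R$. Hence they agree.

For (3), the primitive comparison theorem (\cite[\S6]{RC2}) and induction on $n$ give $R\Gamma(\tilde X,\BB_n)\cong R\Gamma(K^p,\QQ_p)\hot B_n$. By (T1) and a finite \v Cech cover,
\[
R\Gamma(X_{K'},\mF_{r',n})\cong R\Gamma\bigl(K',R\Gamma(\tilde X,\BB_n)\hot\mO(\GG_{r'})\bigr).
\]
We conclude by (\ref{eqCoh}).
\end{proof}

\end{document}
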